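\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,paralist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\i}{\mathrm{i}}
\renewcommand{\d}{\mathrm{d}}

\title{Sharp $L^p$-Estimates for the Wave Equation on Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega$ be a planar polygon, convex or not, and let $L$ be its Dirichlet or Neumann Laplacian. Let $u$ solve $\partial_t^2u+Lu=0$ with data $(f_0,f_1)$. We prove that for each $t\neq0$, however large, and $1<p<\infty$, the bound
\[
\|u(t,\cdot)\|_{L^p}\le C\big(\|f_0\|_{L^p_{\alpha_0}}+\|f_1\|_{L^p_{\alpha_1}}\big)
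\]
holds exactly when $\alpha_0\ge|1/p-1/2|$ and $\alpha_1\ge|1/p-1/2|-1$. Thus the theorem of Miyachi and Peral, endpoint included, survives repeated diffraction at the vertices. The same is true on flat surfaces with conical singularities. The proof factors the propagator through the operator $J_0(t\sqrt L)$, which we show to be bounded on $L^1$. We also obtain local smoothing estimates in the Euclidean range of exponents.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\R^2$ be a \emph{polygon}, that is, a bounded domain whose boundary consists of finitely many disjoint simple closed polygonal curves. Its angles are arbitrary. We also consider \emph{cone surfaces}. These are closed, connected, oriented surfaces $M$ with a metric that is flat outside a finite set $V$ and, near each $v\in V$, is that of a cone of total angle $\beta_v>0$. We write $X$ for either $\Omega$ or $M$. The operator $L\ge0$ is the Dirichlet or Neumann Laplacian in the first case, and the Friedrichs extension of $-\Delta$ in the second.

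The Cauchy problem
\begin{equation}\label{wave}
\partial_t^2u+Lu=0,\qquad u|_{t=0}=f_0,\qquad \partial_tu|_{t=0}=f_1
\end{equation}
is solved by $u(t,\cdot)=\cos(t\sqrt L)f_0+L^{-1/2}\sin(t\sqrt L)f_1$. With $\|f\|_{L^p_\alpha}=\|(\Id+L)^{\alpha/2}f\|_{L^p}$, we ask for which indices one has
\begin{equation}\label{main}
\|u(t,\cdot)\|_{L^p(X)}\le C\big(\|f_0\|_{L^p_{\alpha_0}(X)}+\|f_1\|_{L^p_{\alpha_1}(X)}\big).
\end{equation}

In the plane, Miyachi \cite{Mi} and Peral \cite{Pe} found that exactly $|1/p-1/2|$ derivatives are lost. Seeger, Sogge and Stein \cite{SSS} extended this to smooth closed manifolds, and Smith and Sogge \cite{SmSo} to the exterior of a strictly convex obstacle. On a single cone the wave kernel was computed by Cheeger and Taylor \cite{ChTa}, and $L^p$-bounds for waves on cones were studied by Li and Lohou\'e \cite{LiLo} and by Li \cite{Li}. Blair, Ford and Marzuola \cite{BFM1,BFM2} used the flat cone to obtain Strichartz and spectral cluster estimates on polygons.

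A result on one cone carries over to a polygon only for a short time, before a wave can reach a second vertex. Strichartz estimates can then be iterated, but \eqref{main} cannot, because every step loses derivatives again. For arbitrary $t$, general multiplier theorems \cite{DOS} give \eqref{main} when $\alpha_0$ and $\alpha_1+1$ exceed $2|1/p-1/2|$, which is twice the Euclidean loss. We know of no better bound on a general polygon. Our main result gives the exact answer.

\begin{theorem}\label{thm1}
Let $X$ be a polygon or a cone surface, let $t\in\R\setminus\{0\}$, and let $u$ solve \eqref{wave}.
\begin{asparaenum}[\rm (i)]
\item For $1<p<\infty$, the estimate \eqref{main} holds if and only if
\[
\alpha_0\ge\Big|\frac1p-\frac12\Big|\quad\text{and}\quad\alpha_1\ge\Big|\frac1p-\frac12\Big|-1.
\]
\item For $p=1$, the estimate
\[
\|u(t,\cdot)\|_{L^1(X)}\le C\big(\|(\Id+L)^{\alpha_0/2}f_0\|_{H^1(X)}+\|(\Id+L)^{\alpha_1/2}f_1\|_{H^1(X)}\big)
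\]
holds if and only if $\alpha_0\ge1/2$ and $\alpha_1\ge-1/2$. The Hardy space $H^1(X)$ is defined in Subsection \ref{hardy}.
\end{asparaenum}
In both parts the constant is uniform for $t$ in bounded sets.
\end{theorem}

The same tools, together with the theorem of Guth, Wang and Zhang \cite{GWZ} in the plane, give the analogue for polygons of Sogge's local smoothing conjecture \cite{So}.

\begin{theorem}\label{thm2}
Let $T>0$, $2\le p<\infty$ and $\alpha>\max\{0,1/2-2/p\}$. Then
\[
\|u\|_{L^p([0,T]\times X)}\le C\big(\|f_0\|_{L^p_\alpha(X)}+\|f_1\|_{L^p_{\alpha-1}(X)}\big).
\]
\end{theorem}

We do not track the growth of the constants in time, and we claim nothing for polyhedra in higher dimensions.

The strategy for Theorem \ref{thm1} is taken from the work of Wang and Yan \cite{WaYa} on $ax+b$ groups, which builds on \cite{Pe} and \cite{Ta}. They write the propagator as a spherical mean composed with a multiplier of order $0$, plus the time derivative of that mean composed with a multiplier of order $-1$. On a polygon the geodesic circular mean does not commute with $L$. We use instead the operator $J_0(t\sqrt L)$, which equals the circular mean when $X$ is replaced by the plane. The main point is that it remains bounded on $L^1$ at all times, and that its time derivative maps $W^{1,1}$ to $L^1$.

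To prove this we express the kernel as a finite sum over broken geodesics. For one vertex the formula is Sommerfeld's \cite{Som}. Formulas of this kind for several vertices were found in the physics literature by \v S\v tov\'\i\v cek \cite{St} and by Hannay and Thain \cite{HaTh}; see \cite{Hi,FHH} for the microlocal analysis of multiple diffraction. We give a proof that covers aligned vertices. Near such configurations the formula contains Hilbert-type singular integrals, each of which costs a logarithm of the frequency. The last diffraction gains a power of the frequency, and this absorbs all the logarithms.

Section \ref{s2} collects facts on cone surfaces, Hardy spaces and the diffraction coefficient. The kernel formula is proved in Section \ref{s3}. Sections \ref{s4} and \ref{s5} contain the two halves of Theorem \ref{thm1}, and Section \ref{s6} the proof of Theorem \ref{thm2}.

\section{Preliminaries}\label{s2}
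Implicit constants may depend on $X$ and on an upper bound $T$ for the time.

\subsection{Cone surfaces}
Two copies of $\Omega$ glued along the boundary form a cone surface $M$ with an involution $x\mapsto x^*$. The Dirichlet and Neumann Laplacians of $\Omega$ are the restrictions of the Laplacian of $M$ to odd and even functions. So upper bounds need only be proved on $M$.

Fix a simplicial triangulation of $M$ by flat triangles, with the cone points among its vertices. We enlarge $V$ to be the set of all vertices, allowing $\beta_v=2\pi$. A \emph{segment} is a geodesic arc whose interior avoids $V$. Segments with both ends in $V$ have length at least some $\ell_0>0$.

\begin{lemma}\label{count}
Any two points of $M$ are joined by at most $N_T$ segments of length at most $T$, where $N_T$ depends only on $M$ and $T$.
\end{lemma}
\begin{proof}
Every sufficiently short arc lies in the open star of a vertex. There a segment subtends an angle less than $\pi$ at the vertex, so it crosses a bounded number of edges. Hence the segments of length at most $T$ run through finitely many strips of triangles. Unfolding a strip into the plane shows that it carries at most one segment with given endpoints.
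\end{proof}

In particular, only countably many rays from a point $z\in M$ meet $V$. We parametrize the segments issuing from $z$ by polar coordinates $(r,\theta)$. The map sending a segment to its endpoint is defined almost everywhere, is a local isometry for $\d r^2+r^2\d\theta^2$, and is at most $N_T$-to-one on $\{r\le T\}$.

\subsection{The Hardy space}\label{hardy}
The surface $M$ is bi-Lipschitz equivalent to a smooth one. Hence balls of radius $\rho\le\operatorname{diam}M$ have area comparable to $\rho^2$, and the heat kernel $p_s$ satisfies Gaussian and H\"older estimates \cite{Sa}. In particular, for some $0<\eta<1$ and all $0<s\le1$,
\begin{equation}\label{heat}
\|p_s(\cdot,y)\|_2\lesssim s^{-1/2},\qquad \|p_s(\cdot,y)-p_s(\cdot,y')\|_2\lesssim s^{-1/2}\big(d(y,y')/\sqrt s\big)^\eta.
\end{equation}
The form domain of $L$ is $W^{1,2}(M)$, and waves propagate with speed at most one \cite{Si}.

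An \emph{atom} is either the constant $|M|^{-1}$ or a function $a$ supported in a ball $B$ with $\int a=0$ and $\|a\|_2\le|B|^{-1/2}$. Let $H^1(M)$ be the associated atomic space \cite{CoWe}. We let $H^1(\Omega)$ consist of the functions whose odd (Dirichlet) or even (Neumann) extension lies in $H^1(M)$. We write $m\in S^\sigma$ if $|m^{(j)}(\lambda)|\le C_j(1+|\lambda|)^{\sigma-j}$ on $\R$ for all $j$. The next lemma is of a standard type.

\begin{lemma}\label{mult}
Let $m$ be even. If $m\in S^0$, then $m(\sqrt L)$ maps $H^1(M)$ to $L^1(M)$. If $m\in S^{-1}$, then so does $\nabla m(\sqrt L)$. The norms are controlled by finitely many seminorms of $m$.
\end{lemma}
\begin{proof}
Put $n=m$ in the first case and $n(\lambda)=\lambda m(\lambda)$ in the second, so that $n\in S^0$. Both operators are bounded on $L^2$. This disposes of the constant atom, and of the integral over $B(z,4\rho)$ for an atom $a$ supported in $B(z,\rho)$.

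For $j\ge2$ let $r=2^{j-1}\rho$. Split $n=n^\flat+n^\sharp$ by multiplying $\widehat n$ with an even cutoff to $[-r,r]$, equal to $1$ on $[-r/2,r/2]$. By Taylor's formula, $|n^\sharp(\lambda)|\lesssim(1+r|\lambda|)^{-4}$. By finite propagation speed, $n^\flat$ does not contribute on the annulus $2r\le d(x,z)<4r$. (In the second case $n^\flat$ is odd, so $n^\flat(\lambda)/\lambda$ also has spectrum in $[-r,r]$.) Hence, by \eqref{heat}, the $L^1$-norm on this annulus is at most
\[
Cr\|n^\sharp(\sqrt L)a\|_2\lesssim r\|(\Id+r^2L)^{-2}a\|_2\lesssim(\rho/r)^\eta .
\]
Now sum over $j$.
\end{proof}

\subsection{The diffraction coefficient}
For a vertex of angle $\beta$ set
\[
A(z)=\frac1{2\beta}\Big(\cot\frac{\pi(z-\pi)}\beta-\cot\frac{\pi(z+\pi)}\beta\Big).
\]
Angles $\theta$ are taken modulo $\beta$. Let $\eps_\pm$ be the representative of $\theta\mp\pi$ in $[-\beta/2,\beta/2)$, and let $\zeta\in C_c^\infty(-1,1)$ be even and equal to $1$ near $0$. Then
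\begin{equation}\label{poles}
A(\theta+\i s)=\frac{\zeta(s)}{2\pi}\Big(\frac1{\eps_++\i s}-\frac1{\eps_-+\i s}\Big)+A^\flat(\theta,s),\qquad|\partial_s^mA^\flat|\le C_m\e^{-c|s|}.
\end{equation}
In particular, $A(\theta+\i s)$ lies in $L^1\cap L^{3/2}(\d\theta\,\d s)$. Let $A_\theta^\pm$ be the limit of $A(\theta'+\i\,\cdot)$, as a distribution in $s$, when $\theta'\to\theta\pm0$. Since $(\pm0+\i s)^{-1}=\pm\pi\delta_0-\i\,\mathrm{p.v.}\,s^{-1}$, we may define
\begin{equation}\label{jump}
a_\theta:=A^-_\theta+\one_{\{\theta=\pi\}}\delta_0=A^+_\theta+\one_{\{\theta=-\pi\}}\delta_0 .
\end{equation}
For $\theta\ne\pm\pi$ this is just the function $A(\theta+\i\,\cdot)$.

\begin{lemma}\label{split}
For all $\theta$ and $N\ge2$ there are measures $\mu,\nu$ on $\R$ such that $a_\theta=\mu+N^{-1}\nu'$, $\|\mu\|\lesssim\log N$ and $\|\nu\|\lesssim1$.
\end{lemma}
\begin{proof}
The function $\eps/(\eps^2+s^2)$ has mass at most $\pi$. So by \eqref{poles} it suffices to treat $s/(\eps^2+s^2)$ on $|s|<1$, understood as a principal value if $\eps=0$. Its restriction to $|s|\ge1/N$ has mass at most $2\log N$. Its restriction to $|s|<1/N$ is the derivative of $-\one_{\{|s|<1/N\}}\int_{|s|}^{1/N}\tau(\eps^2+\tau^2)^{-1}\d\tau$, which has mass at most $2/N$.
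\end{proof}

\section{An explicit formula for the kernel}\label{s3}
Let $x,y\in M\setminus V$. A \emph{chain} $\gamma$ of order $k\ge0$ from $y$ to $x$ is a sequence of segments $e_0,\dots,e_k$, where $e_0$ starts at $y$, $e_k$ ends at $x$, and $e_j$ starts at the point $v_j\in V$ where $e_{j-1}$ ends. Let $r_j$ be the length of $e_j$ and let $\ell=\sum r_j$. Let $\theta_j$ be the counterclockwise angle from $e_{j-1}$ to $e_j$, both viewed as issuing from $v_j$. Thus $\theta_j=\pi$ means that the chain makes a straight angle on its right, and $\theta_j=-\pi$ that it does so on its left. By Lemma \ref{count}, the number and the order of the chains with $\ell\le T$ are bounded uniformly in $x$ and $y$.

For $s\in\R^k$ put $\sigma_0=0$, $\sigma_j=s_1+\dots+s_j$ and
\[
P=(P_0,P_1)=\sum_{j=0}^kr_j\big(\cosh(\sigma_k-\sigma_j),\sinh(\sigma_k-\sigma_j)\big),\qquad R=\sqrt{P_0^2-P_1^2}.
\]
Then
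\begin{equation}\label{R}
R^2=\sum_{i,j}r_ir_j\cosh(\sigma_i-\sigma_j)=Y_+Y_-,\qquad Y_\pm=\sum_jr_j\e^{\pm\sigma_j}.
\end{equation}
So $R\ge\ell$, and $R\to\infty$ as $s\to\infty$. The $s$-derivatives of positive order of $\log Y_\pm$ are bounded independently of the $r_j$. Hence all $s$-derivatives of $R$ are $O(R)$.

Let $K$ be a smooth radial function on $\R^2$ supported in the disc of radius $T$. We identify $K$ with its profile and define
\begin{equation}\label{T}
\T_yK(x)=\sum_\gamma\big\langle a_\gamma,K(R)\big\rangle,\qquad a_\gamma=a_{\theta_1}\otimes\dots\otimes a_{\theta_k}.
\end{equation}
The sum is over the chains from $y$ to $x$, and $a_{\theta_j}$ is formed with $\beta=\beta_{v_j}$. A chain of order $0$ contributes $K(r_0)$. By Lemma \ref{split} with $N=2$,
\begin{equation}\label{crude}
|\langle a_\gamma,K(R)\rangle|\lesssim\|K\|_{C^k}.
\end{equation}

\begin{proposition}\label{formula}
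Let $y\in M\setminus V$.
\begin{asparaenum}[\rm (a)]
\item The function $\T_yK$ lies in the domain of $L$, and $L\T_yK=\T_y(-\Delta K)$.
\item Let $F$ be an even Schwartz function with $\widehat F$ compactly supported, and let $K_F$ be the convolution kernel of $F(\sqrt{-\Delta})$ on $\R^2$. Then the kernel of $F(\sqrt L)$ is $F(\sqrt L)(x,y)=\T_yK_F(x)$.
\end{asparaenum}
\end{proposition}
\begin{proof}
\textbf{Step 1: a single chain.} Let $k\ge1$. Keep $e_0,\dots,e_{k-1}$ fixed and let $(r,\theta)=(r_k,\theta_k)$ vary, with $\theta\ne\pm\pi$. Write $K(R)=\kappa(P)$. We have $\partial_rP=(1,0)$, $\partial_{s_k}P=(P_1,P_0-r)$ and $P_1\partial_0\kappa+P_0\partial_1\kappa=0$. It follows that
\[
\partial_{s_k}[\kappa(P)]=-r\,\partial_1\kappa(P),\qquad\partial_{s_k}^2[\kappa(P)]=r\,\partial_0\kappa(P)+r^2\partial_1^2\kappa(P).
\]
Since $A$ is holomorphic, applying $\partial_\theta$ to $W=\langle a_\gamma,\kappa(P)\rangle$ amounts to applying $\i\partial_{s_k}$ to $\kappa(P)$. Let $\mathbf t$ be the unit tangent of $e_k$ at $x$ and $\mathbf n$ its left normal. Then
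\begin{align}
\nabla W&=\langle a_\gamma,\partial_0\kappa(P)\rangle\,\mathbf t-\i\langle a_\gamma,\partial_1\kappa(P)\rangle\,\mathbf n,\label{grad}\\
\Delta W&=\langle a_\gamma,(\partial_0^2-\partial_1^2)\kappa(P)\rangle=\langle a_\gamma,(\Delta K)(R)\rangle.\label{lap}
\end{align}
Both formulas also hold for $k=0$.

\textbf{Step 2: the jumps cancel.} Fix $x_0\in M\setminus V$. If $x_0=y$, we set aside the short segment from $y$ to $x$, which contributes a smooth function near $x_0$. Finitely many segments of length at most $T+1$ run from $V\cup\{y\}$ to $x_0$. The lines containing them cut a small disc about $x_0$ into open sectors. Let $S$ be one of these.

Let $\gamma$ be a chain from $y$ to $x_0$ of length at most $T+1$, and suppose that $S$ lies to the right of its last segment. Call $m\in\{0,\dots,k\}$ \emph{admissible} if $\theta_j=\pi$ for all $j>m$. Then the path $e_m\cdots e_k$, together with a thin strip on its right, unfolds along a straight line. For $x\in S$ this strip contains a segment from the start of $e_m$ to $x$. Substituting it for $e_m,\dots,e_k$ gives a chain $\gamma_m(x)$ of order $m$. If $S$ lies to the left, we make the same definitions with $-\pi$ in place of $\pi$.

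If the disc is small, every chain of length at most $T$ from $y$ to $x\in S$ arises from exactly one pair $(\gamma,m)$. To see this, unfold the strip of triangles through which its last segment runs, and let $x\to x_0$. The segment tends to a straight path. At every vertex that this path touches, the strip fills the straight angle on the side of $S$.

The last angle of $\gamma_m(x)$ differs from $\pm\pi$, so Step 1 applies to each term of \eqref{T} in $S$. Now let $x\to x_0$ in $S$, with $S$ on the right of $\gamma$. The last length of $\gamma_m(x)$ tends to $r_m+\dots+r_k$, and its last angle tends to $\theta_m$ from below. Hence, for $\varphi\in\{\kappa,\partial_0\kappa,\partial_1\kappa\}$, the pairing $\langle a_{\gamma_m(x)},\varphi(P)\rangle$ tends to
\[
\big\langle a_{\theta_1}\otimes\dots\otimes a_{\theta_{m-1}}\otimes A^-_{\theta_m}\otimes\delta_0\otimes\dots\otimes\delta_0,\ \varphi(P)\big\rangle,
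\]
where $P$ is now that of $\gamma$. For $m=0$ only the factors $\delta_0$ are present. Expand $a_\gamma$ by the first identity in \eqref{jump}, starting from the last factor. This shows that the sum of these limits over the admissible $m$ is $\langle a_\gamma,\varphi(P)\rangle$. If $S$ is on the left, the second identity in \eqref{jump} gives the same sum.

By \eqref{grad}, the limits of $\T_yK$ and of its gradient at $x_0$ are therefore independent of $S$. So $\T_yK$ is $C^1$ on $M\setminus V$ and is locally smooth off finitely many lines. By \eqref{lap} and Green's formula, $\Delta\T_yK=\T_y\Delta K$ on $M\setminus V$ in the sense of distributions.

\textbf{Step 3: the vertices.} By \eqref{crude}, both $U=\T_yK$ and $\Delta U$ are bounded. Choose $\chi_i\in C_c^\infty(M\setminus V)$ with $0\le\chi_i\le1$, $\chi_i\to1$ and $\|\nabla\chi_i\|_2\to0$. Integration by parts gives
\[
\int\chi_i^2|\nabla U|^2\le2\|U\|_\infty\|\Delta U\|_1+4\|U\|_\infty^2\|\nabla\chi_i\|_2^2 .
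\]
Hence $U\in W^{1,2}(M)$. Since $C_c^\infty(M\setminus V)$ is dense in this space, (a) follows.

By (a) and uniqueness for \eqref{wave}, we have $\cos(t\sqrt L)\T_yK=\T_y\cos(t\sqrt{-\Delta})K$. Integrating against $\widehat F$ gives $F(\sqrt L)\T_yK=\T_y(K_F*K)$. Let $K$ run through a radial approximate identity. Once its support is small, $\T_yK=K(d(\cdot,y))$. The kernel of $F(\sqrt L)$ is continuous by \eqref{heat}, so (b) follows in the limit.
\end{proof}

\section{Proof of Theorem \ref{thm1}: the sufficiency part}\label{s4}
The central estimate is the following.

\begin{proposition}\label{means}
Let $T>0$.
\begin{asparaenum}[\rm (a)]
\item If $F$ is an even Schwartz function with $\widehat F$ supported in $[-T,T]$, then
\[
\|F(\sqrt L)\|_{L^q(M)\to L^q(M)}\le C_T\|K_F\|_{L^1(\R^2)},\qquad1\le q\le\infty.
\]
\item For $0<t\le T$ and $f\in W^{1,2}(M)$,
\[
\|J_0(t\sqrt L)f\|_1\le C_T\|f\|_1,\qquad\|\partial_tJ_0(t\sqrt L)f\|_1\le C_T\big(\|\nabla f\|_1+\|f\|_1\big).
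\]
\end{asparaenum}
\end{proposition}

We first estimate one term of \eqref{T}. Fix $k\ge1$ and $e_0,\dots,e_{k-1}$, and write $(r,\theta)=(r_k,\theta_k)$. Let $w(r,s)$ be a function that is bounded together with all its $s$-derivatives. For $K\in C^\infty[0,\infty)$ vanishing on $[T,\infty)$, set
\[
W[K](r,\theta)=\langle a_\gamma,wK(R)\rangle,\qquad\|W[K]\|=\iint|W[K]|\,r\,\d r\,\d\theta .
\]

\begin{lemma}\label{key}
We have $\|W[K]\|\lesssim\int_0^\infty|K(R)|R\,\d R$, uniformly in $e_0,\dots,e_{k-1}$. Moreover, if these segments are fixed, then $\|W[K]\|\to0$ whenever $K$ stays bounded in $L^1(0,T)$ and tends to $0$ as a distribution on $(0,\infty)$.
\end{lemma}
\begin{proof}
Let $s'=(s_1,\dots,s_{k-1})$ and $\rho=r_0+\dots+r_{k-1}$. By \eqref{R},
\[
R^2=b^2+r^2+2br\cosh\tau,\qquad\tau=s_k-s_*,
\]
where $b\ge\rho$ and $s_*$ depend only on $s'$ and $r_0,\dots,r_{k-1}$. Thus $R\ge r$ and $\partial_rR\ge1$. For fixed $s$ and any function $G$ this gives
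\begin{equation}\label{radial}
\int_0^\infty|G(R)|\,r\,\d r\le\int_0^\infty|G(R)|R\,\d R .
\end{equation}
When $k=1$, the first assertion follows from \eqref{radial} and $A\in L^1(\d\theta\,\d s)$.

For the remaining assertions the constants may depend on a lower bound for $\rho$. This is harmless, because $\rho\ge\ell_0$ when $k\ge2$. Since $R\ge\rho$, we may cut $K$ off so that it vanishes on $(-\infty,\rho/2]$. Normalize $\|K\|_{L^1(\R)}\le1$.

Take $\phi\in C_c^\infty(-1,1)$ with integral $1$ and let $\phi_j=2^j\phi(2^j\cdot)$. Write $K=\sum_{j\ge0}K_j$ with $K_0=K*\phi_0$ and $K_j=K*(\phi_j-\phi_{j-1})$. Then $\|K_j^{(m)}\|_1\lesssim2^{jm}$, and for $j\ge1$ we have $K_j=2^{-j}G_j'$ with $\|G_j\|_1\lesssim1$. All these functions vanish on $[T+1,\infty)$. We claim that
\begin{equation}\label{gain}
\|W[K_j]\|\lesssim(1+j)^{k-1}2^{-j/15}.
\end{equation}
Summing over $j$ then gives the first assertion. For the second, each $K_j$ tends to $0$ in $C^k$, so it suffices to combine \eqref{gain} with dominated convergence.

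To prove \eqref{gain}, apply Lemma \ref{split} with $N=2^{2j+1}$ to $a_{\theta_1},\dots,a_{\theta_{k-1}}$, and expand the tensor product. In a term with $m\ge1$ factors $N^{-1}\nu'$, move the derivatives onto $wK_j(R)$. By \eqref{radial}, such a term has norm at most $C(1+j)^{k-1}N^{-m}2^{jm}$, which is acceptable. The remaining term is an integral in $s'$ against a measure of mass $O((1+j)^{k-1})$. So it suffices to show, uniformly in $s'$, that
\begin{equation}\label{last}
\iint\Big|\int wK_j(R)A(\theta+\i s_k)\,\d s_k\Big|\,r\,\d r\,\d\theta\lesssim2^{-j/15}.
\end{equation}

The case $j=0$ follows from \eqref{radial}. Let $j\ge1$ and $\delta=2^{-j/5}$. Since $\partial_rR\ge1$, the region $r<\delta$ contributes $O(\delta)$. The regions $|\tau|<2\delta$ and $\min|\eps_\pm|<\delta$ contribute $O(\delta^{1/3})$, by \eqref{radial}, \eqref{poles} and H\"older's inequality. On the rest we insert a smooth cutoff $\chi(\tau/\delta)$ to $|\tau|\ge\delta$ and integrate by parts, using
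\[
K_j(R)=2^{-j}\,\frac{R}{br\sinh\tau}\,\partial_{s_k}[G_j(R)].
\]
The factor $R/(br\sinh\tau)$ is $O(\delta^{-2})$ and its $s_k$-derivative is $O(\delta^{-3})$. Also $|A|\lesssim\delta^{-1}\e^{-c|s_k|}$ and $|A'|\lesssim\delta^{-2}\e^{-c|s_k|}$ there. By \eqref{radial}, this part is $O(2^{-j}\delta^{-4})=O(\delta)$. This proves \eqref{last}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{means}]
Fix $y$ and integrate \eqref{T} in $x$, using polar coordinates for the last segment. The chains of order $0$ contribute at most $\|K_F\|_{L^1(\R^2)}$. The others fall into a bounded number of families covered by Lemma \ref{key}, with $w=1$. This gives (a) for $q=1$. The other cases follow by duality and interpolation.

For (b), let $\varphi_\eps\ge0$ be a smooth radial approximate identity on $\R^2$, supported in the disc of radius $\eps$. Let $\omega_t$ be the normalized arc length measure on the circle of radius $t$. The function $F(\lambda)=J_0(t\lambda)\widehat{\varphi_\eps}(\lambda)$ has $K_F=\varphi_\eps*\omega_t$. So the first bound follows from (a) on letting $\eps\to0$.

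The kernel of $\partial_tF$ is $K=\partial_t(\varphi_\eps*\omega_t)$. It is the divergence of the radial vector field $-\varphi_\eps*(\frac x{|x|}\omega_t)$. Thus
\[
K(R)=h'(R)+h(R)/R,\qquad\|h\|_{L^1(\R^2)}\le1 .
\]
We estimate $\int\T_yK(x)f(y)\,\d y$, and by density we may assume that $f$ is Lipschitz.

For the chains of order $0$, use polar coordinates at $x$. On almost every ray, $\int fKr\,\d r=-\int(\partial_rf)\,h\,r\,\d r$. So their contribution at $x$ is at most $\int\sum_\gamma|h(r_0)||\nabla f(y)|\,\d y$, whose integral in $x$ is at most $\|\nabla f\|_1$.

For the chains of order $k\ge1$, fix $v_1$ and $e_1,\dots,e_{k-1}$. Parametrize $e_0$ by polar coordinates $(r_0,\theta_0)$ at $v_1$. The angles $\theta_j$ do not depend on $r_0$. By \eqref{R},
\[
c:=\partial_{r_0}R=\cosh\big(\tfrac12\log(Y_+/Y_-)\big),\qquad\partial_{r_0}c=(1-c^2)/R .
\]
For fixed $s$, an integration by parts therefore gives
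\[
\int_0^\infty fK(R)\,r_0\,\d r_0=\int_0^\infty h(R)\Big(w_1\,\partial_{r_0}f+w_2\frac f{r_0}\Big)r_0\,\d r_0,
\]
where $w_1=-1/c$ and $w_2=r_0/(Rc^2)-1/c$. These weights are bounded together with all their $s$-derivatives. Applying Lemma \ref{key} to $h$, we bound the $L^1$-norm in $x$ by
\[
C\iint_{r_0\le T+1}\Big(|\partial_{r_0}f|+\frac{|f|}{r_0}\Big)r_0\,\d r_0\,\d\theta_0 .
\]
On each ray, another integration by parts gives
\[
\int_0^{T+1}|f|\,\d r_0\le\int_0^{T+2}\big(|\partial_{r_0}f|+|f|\big)r_0\,\d r_0 .
\]
By Lemma \ref{count}, the total is $O(\|\nabla f\|_1+\|f\|_1)$. Let $\eps\to0$ to finish the proof.
\end{proof}

We can now carry out the factorization.

\begin{proposition}\label{H1}
Let $0<t\le T$, and let $m_0\in S^{-1/2}$ and $m_1\in S^{1/2}$ be even. Then $m_0(\sqrt L)\cos(t\sqrt L)$ and $m_1(\sqrt L)L^{-1/2}\sin(t\sqrt L)$ map $H^1(M)$ to $L^1(M)$. The norms are controlled by $T$ and finitely many seminorms of the symbols.
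\end{proposition}
\begin{proof}
Write the Hankel function $H_0^{(1)}(z)$ as $\e^{\i z}\hh(z)$, and put $\hh_1=\i\hh+\hh'$. On $z\ge1$, both $\hh$ and $\hh_1$ are symbols of order $-1/2$. We have
\[
2J_0=\e^{\i z}\hh+\e^{-\i z}\overline\hh,\qquad2J_0'=\e^{\i z}\hh_1+\e^{-\i z}\overline{\hh_1},
\]
and the Wronskian is $\hh\overline{\hh_1}-\hh_1\overline\hh=-4\i/(\pi z)$. Solving for $\e^{\i z}$ yields
\begin{equation}\label{factor}
\e^{\i z}=\frac{\i\pi z}2\Big(\overline{\hh_1(z)}\,J_0(z)-\overline{\hh(z)}\,J_0'(z)\Big).
\end{equation}

Let $\chi\in C_c^\infty(\R)$ be even and equal to $1$ on $[-1,1]$. Multiplied by $\chi(t\lambda)$, each of our two multipliers lies in $S^0$ uniformly for $0<t\le T$. For the remainder, take real or imaginary parts in \eqref{factor} with $z=t\lambda$. Each operator then takes the form
\[
n_0(\sqrt L)+J_0(t\sqrt L)\,n_1(\sqrt L)+\partial_t\big[J_0(t\sqrt L)\big]\,n_2(\sqrt L),
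\]
with even symbols $n_0,n_1\in S^0$ and $n_2\in S^{-1}$, uniformly in $t$. By Proposition \ref{means}(b), the $L^1$-norm of its value on $f$ is at most a constant times
\[
\sum_{j=0}^2\|n_j(\sqrt L)f\|_1+\|\nabla n_2(\sqrt L)f\|_1 .
\]
Lemma \ref{mult} bounds this by $C\|f\|_{H^1}$.
\end{proof}

\begin{proof}[Proof of the sufficiency part of Theorem \ref{thm1}]
Part (ii) is contained in Proposition \ref{H1}. For (i), consider the analytic families
\[
\e^{z^2}(\Id+L)^{-z/4}\cos(t\sqrt L),\qquad\e^{z^2}(\Id+L)^{1/2-z/4}\,\frac{\sin(t\sqrt L)}{\sqrt L}.
\]
They are uniformly bounded on $L^2$ for $\operatorname{Re}z=0$, and from $H^1$ to $L^1$ for $\operatorname{Re}z=1$. Analytic interpolation \cite{FeSt} at $z=2/p-1$ gives the endpoint case of \eqref{main} for $1<p\le2$. Duality gives $p>2$. Larger indices follow because negative powers of $\Id+L$ are bounded on $L^p$.
\end{proof}

\section{Proof of Theorem \ref{thm1}: the necessity part}\label{s5}
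Let $0\ne\psi\in C_c^\infty(0,\infty)$ be real, let $\Lambda\ge2$ and $0\le t\le T$, and put
\[
F_t(\lambda)=\e^{\i t|\lambda|}\psi(|\lambda|/\Lambda),\qquad K^t=K_{F_t}.
\]
Cutting $\widehat{F_t}$ off smoothly outside $[-T-1,T+1]$ changes $F_t$ by $O(\Lambda^{-\infty})$ in every Schwartz seminorm. So Propositions \ref{formula}(b) and \ref{means}(a) apply to $F_t$ up to negligible errors, which we suppress.

We have $K^t(R)=\frac1{2\pi}\int_0^\infty F_t(\lambda)J_0(\lambda R)\lambda\,\d\lambda$. Suppose that $\Lambda t\ge1$. Integration by parts shows that, for $R\ge t/2$,
\begin{equation}\label{euc}
K^t(R)=\frac{\Lambda^2}{4\pi}\int\e^{\i\Lambda\mu(t-R)}\psi(\mu)\,\overline{\hh(\Lambda\mu R)}\,\mu\,\d\mu
\end{equation}
up to an error that is $O(\Lambda^{2+m}(\Lambda t)^{-N})$ in $C^m$ for all $m$ and $N$. The same bound holds for $K^t$ itself on $R\le t/2$.

\begin{proof}[Proof of the necessity part of Theorem \ref{thm1}]
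By symmetry and duality we may assume $t>0$ and $1\le p\le2$. Fix $y\in M\setminus V$. If $X=\Omega$, take $y$ in the interior of $\Omega$ and replace each kernel $F(\sqrt L)(\cdot,y)$ below by $F(\sqrt L)(\cdot,y)\pm F(\sqrt L)(\cdot,y^*)$.

Let $f=\psi(\sqrt L/\Lambda)(\cdot,y)$ and $\alpha\in\R$. By \eqref{heat} and finite propagation speed, the function $\Lambda^{-\alpha}(\Id+L)^{\alpha/2}f$ has $L^2$-norm $O(\Lambda(1+\Lambda r)^{-N})$ outside $B(y,r)$, for every $N$. It also has mean zero, so it is a bounded multiple of a molecule in the sense of \cite{CoWe}. Therefore
\begin{equation}\label{data}
\|f\|_{L^p_\alpha}\lesssim\Lambda^{\alpha+2-2/p},\qquad\|(\Id+L)^{\alpha/2}f\|_{H^1}\lesssim\Lambda^\alpha .
\end{equation}
For $\sqrt Lf$ the same bounds hold with $\alpha+1$ in the exponents on the right. Take the data $(f,0)$ or $(0,\sqrt Lf)$. Then $u(t,\cdot)=\T_yK$, where $K$ is the real or the imaginary part of $K^t$. We claim that
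\begin{equation}\label{lower}
\|u(t,\cdot)\|_p\gtrsim\Lambda^{3/2-1/p}\qquad\text{for large }\Lambda .
\end{equation}
Comparison with \eqref{data} then forces $\alpha_0\ge1/p-1/2$ and $\alpha_1+1\ge1/p-1/2$.

By \eqref{euc},
\[
\Lambda^{-1/2}K(R)=\Lambda g(\Lambda(R-t))+O\big((1+\Lambda|R-t|)^{-2}\big),
\]
where $g$ is a nonzero Schwartz function with integral zero. So $\Lambda^{-1/2}K$ is bounded in $L^1$ and tends to $0$ as a distribution. By the second assertion of Lemma \ref{key}, the chains of positive order contribute $o(\Lambda^{1/2})$ in $L^1(M)$.

Take a segment of length $t$ from $y$ to a point of $M\setminus V$, and a small flat disc $D$ about that point. We view $D$ as a subset of $\R^2$. By the proof of Lemma \ref{count}, there are distinct points $z_1,\dots,z_n\in\R^2$ such that each relevant segment from $y$ or $y^*$ to $x\in D$ unfolds onto some $[z_i,x]$. For given $x$ and $i$ there is at most one such segment, since its direction and length determine it. If $z_1$ comes from the segment we started with, then for $i=1$ there is always one.

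Distinct circles meet in finitely many points. So we may move the centre of $D$ along the circle $|x-z_1|=t$, and shrink $D$, until $\overline D$ misses the circles $|x-z_i|=t$ with $i\ge2$. On $D$ the chains of order $0$ then contribute $K(|x-z_1|)+o(\Lambda^{1/2})$.

Let $E=\{x\in D:\ ||x-z_1|-t|\le C/\Lambda\}$, with $C$ so large that $g\not\equiv0$ on $[-C,C]$. Then $\int_E|u(t,\cdot)|\gtrsim\Lambda^{1/2}$ and $|E|\lesssim\Lambda^{-1}$. H\"older's inequality gives \eqref{lower}.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{s6}
We keep the notation of Section \ref{s5}. The classical bound $\|K^t\|_{L^1(\R^2)}\lesssim(1+\Lambda t)^{1/2}$ and Proposition \ref{means}(a) give
\begin{equation}\label{fixed}
\|F_t(\sqrt L)\|_{L^q\to L^q}\lesssim(1+\Lambda t)^{1/2},\qquad1\le q\le\infty .
\end{equation}
We shall prove that, for every small $\eps>0$,
\begin{equation}\label{L4}
\|F_t(\sqrt L)f\|_{L^4([0,T]\times M)}\lesssim\Lambda^{3\eps}\|f\|_4 .
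\end{equation}
Theorem \ref{thm2} follows by interpolating \eqref{L4} with the $L^2$-bound and with \eqref{fixed} for $q=\infty$, and summing over dyadic $\Lambda$. On $\R^2$, the estimate \eqref{L4} is the theorem of \cite{GWZ}, after rescaling.

Put $\delta=\Lambda^{-1+\eps}$. By \eqref{fixed} we may assume $t\ge4\delta$. We treat the terms of \eqref{T} in two cases.

\smallskip\noindent\textbf{Case 1: chains of order $0$.}
Fix one of the finitely many strips of triangles and unfold it. Let $y$ lie in the first triangle and $x$ in the last. The arc $[y,x]$ runs through the strip exactly when each endpoint $v$ of each interior edge lies on a prescribed side of the oriented line from $y$ to $x$. This condition reads $\pm\sin(\vartheta_v(x)-\vartheta_v(y))>0$, where $\vartheta_v$ is the polar angle about $v$. So the kernel is $K^t(|x-y|)$ times finitely many indicator functions of such conditions.

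Replace $\one_{\{\pm\sin\vartheta>0\}}$ by its Fej\'er mean of degree about $\Lambda^3$. This mean takes values in $[0,1]$, its Fourier coefficients have absolute sum $O(\log\Lambda)$, and the error is $O(\Lambda^{-3}\log\Lambda)$ in $L^1$. Since $|K^t|\lesssim\Lambda^2$, Schur's test shows that the error operator is bounded. Each Fourier mode multiplies the kernel by unimodular functions of $x$ and of $y$. Thus the Euclidean estimate gives \eqref{L4} for these chains.

\smallskip\noindent\textbf{Case 2: chains of order $k\ge1$.}
By \eqref{euc}, up to negligible errors $K^t$ is an average over $\mu\sim1$ of functions
\[
\Lambda^{3/2}t^{-1/2}\e^{-\i\Lambda\mu R}B(R),\qquad\operatorname{supp}B\subset[t-\delta,t+\delta],\quad|B^{(m)}|\lesssim\delta^{-m}.
\]
Fix $v_1$, $v_k$ and $e_1,\dots,e_{k-1}$. Use polar coordinates $(r_0,\theta_0)$ at $v_1$ for $y$, and $(r,\theta)$ at $v_k$ for $x$. Let $W$ be the corresponding term of \eqref{T}. By \eqref{crude} we may discard the region where $\min(r_0,r)<\Lambda^{-C}$, for a large $C$. Then $|s|\lesssim\log\Lambda$ on the support of $B(R)$.

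If $\ell>t+\delta$, then $W=0$. If $\ell<t-2\delta$, we claim that $W=O(\Lambda^{-\infty})$. Let $Z=s\cdot\nabla_s$. From \eqref{R} and the inequality $\tau\sinh\tau\ge2(\cosh\tau-1)$ we get, on the support of $B(R)$,
\[
ZR\ge R-\ell\ge\delta,\qquad|Z^mR|\lesssim(\log\Lambda)^mZR .
\]
The function $(s\partial_s)^m(\eps_\pm+\i s)^{-1}$ is a constant multiple of $(\eps_\pm+\i s)^{-1}$ plus a function of bounded mass. So by \eqref{poles} and Lemma \ref{split}, $(s\partial_s)^ma_\theta$ is a distribution of order at most one, uniformly in $\theta$. We may therefore integrate by parts repeatedly with $(\Lambda\mu\,ZR)^{-1}Z$. Each step gains $\Lambda^{-\eps}$ up to logarithms, while the final pairing costs a fixed power of $\Lambda$. This proves the claim.

It remains to treat $|t-\ell|\le2\delta$. On the support of $B(R)$ we then have $r_{j-1}r_js_j^2\le R^2-\ell^2\lesssim t\delta$. Put $m_\rho(\vartheta)=\int_{|s|\le\rho}|A(\vartheta+\i s)|\,\d s$. By \eqref{poles},
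\[
\|m_\rho\|_1\lesssim\rho\log(2+1/\rho),\qquad\|m_\rho\|_q\lesssim\rho^{1/q}\quad(1<q<\infty).
\]
If $k=1$, then $|W|\lesssim\Lambda^{3/2}t^{-1/2}m_\rho(\theta-\theta_0)$ with $\rho=C(t\delta/(r_0r))^{1/2}$. If $k\ge2$, then $t\gtrsim1$, and we apply Lemma \ref{split} with $N=\Lambda^2$ in the variables $s_2,\dots,s_{k-1}$. For almost all $\theta_1,\theta_k$ this gives
\[
|W|\lesssim\Lambda^{3/2}(\log\Lambda)^k\,m_{\rho_0}(\theta_1)\,m_{\rho_1}(\theta_k),\qquad\rho_0=C\sqrt{\delta/r_0},\quad\rho_1=C\sqrt{\delta/r}.
\]
Use Young's inequality in the first case, and the bound $\|m_{\rho_0}\|_{4/3}\|m_{\rho_1}\|_4$ in the second. In both, $W$ maps $L^4(\d\theta_0)$ to $L^4(\d\theta)$ with norm at most $C\Lambda^{2\eps}\delta^{-1}(r_0r)^{-1/2}$.

Let $g(r_0)$ be the $L^4(\d\theta_0)$-norm of $f$ at radius $r_0\le T+1$, and let $g=0$ otherwise. The $L^4(\d\theta)$-norm of the output at radius $r$ is then at most
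\[
C\Lambda^{2\eps}r^{-1/2}\,\delta^{-1}\int_{|t-\ell|\le2\delta}r_0^{1/2}g(r_0)\,\d r_0 .
\]
Since $\ell=r_0+r+\mathrm{const}$, the last integral is a convolution in $t$. Raise this bound to the fourth power and integrate against $r\,\d r\,\d t$ over $\Lambda^{-C}\le r\le T+1$. By Young's inequality and Lemma \ref{count}, the result is at most
\[
C\Lambda^{8\eps}\log\Lambda\int r_0^2\,g(r_0)^4\,\d r_0\lesssim\Lambda^{9\eps}\|f\|_4^4 .
\]
This proves \eqref{L4}, and with it Theorem \ref{thm2}.\qed

\begin{thebibliography}{99}
\bibitem{BFM1} M. D. Blair, G. A. Ford and J. L. Marzuola, Strichartz estimates for the wave equation on flat cones, \emph{Int. Math. Res. Not.} (2013).
\bibitem{BFM2} M. D. Blair, G. A. Ford and J. L. Marzuola, $L^p$-bounds on spectral clusters associated to polygonal domains, \emph{Rev. Mat. Iberoam.} 34 (2018).
\bibitem{ChTa} J. Cheeger and M. Taylor, On the diffraction of waves by conical singularities I, II, \emph{Comm. Pure Appl. Math.} 35 (1982).
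\bibitem{CoWe} R. R. Coifman and G. Weiss, Extensions of Hardy spaces and their use in analysis, \emph{Bull. Amer. Math. Soc.} 83 (1977).
\bibitem{DOS} X. T. Duong, E. M. Ouhabaz and A. Sikora, Plancherel-type estimates and sharp spectral multipliers, \emph{J. Funct. Anal.} 196 (2002).
\bibitem{FeSt} C. Fefferman and E. M. Stein, $H^p$ spaces of several variables, \emph{Acta Math.} 129 (1972).
\bibitem{FHH} G. A. Ford, A. Hassell and L. Hillairet, Wave propagation on Euclidean surfaces with conical singularities. I: Geometric diffraction, \emph{J. Spectr. Theory} 8 (2018).
\bibitem{GWZ} L. Guth, H. Wang and R. Zhang, A sharp square function estimate for the cone in $\R^3$, \emph{Ann. of Math.} 192 (2020).
\bibitem{HaTh} J. H. Hannay and A. Thain, Exact scattering theory for any straight reflectors in two dimensions, \emph{J. Phys. A} 36 (2003).
\bibitem{Hi} L. Hillairet, Contribution of periodic diffractive geodesics, \emph{J. Funct. Anal.} 226 (2005).
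\bibitem{Li} H.-Q. Li, Estimations $L^p$ de l'\'equation des ondes sur les vari\'et\'es \`a singularit\'e conique, \emph{Math. Z.} 272 (2012).
\bibitem{LiLo} H.-Q. Li and N. Lohou\'e, Estimations $L^p$ des solutions de l'\'equation des ondes sur certaines vari\'et\'es coniques, \emph{Trans. Amer. Math. Soc.} 355 (2003).
\bibitem{Mi} A. Miyachi, On some estimates for the wave equation in $L^p$ and $H^p$, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 27 (1980).
\bibitem{Pe} J. C. Peral, $L^p$ estimates for the wave equation, \emph{J. Funct. Anal.} 36 (1980).
\bibitem{Sa} L. Saloff-Coste, Uniformly elliptic operators on Riemannian manifolds, \emph{J. Differential Geom.} 36 (1992).
\bibitem{SSS} A. Seeger, C. D. Sogge and E. M. Stein, Regularity properties of Fourier integral operators, \emph{Ann. of Math.} 134 (1991).
\bibitem{Si} A. Sikora, Riesz transform, Gaussian bounds and the method of wave equation, \emph{Math. Z.} 247 (2004).
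\bibitem{SmSo} H. F. Smith and C. D. Sogge, $L^p$ regularity for the wave equation with strictly convex obstacles, \emph{Duke Math. J.} 73 (1994).
\bibitem{So} C. D. Sogge, Propagation of singularities and maximal functions in the plane, \emph{Invent. Math.} 104 (1991).
\bibitem{Som} A. Sommerfeld, Mathematische Theorie der Diffraction, \emph{Math. Ann.} 47 (1896).
\bibitem{St} P. \v S\v tov\'\i\v cek, The Green function for the two-solenoid Aharonov--Bohm effect, \emph{Phys. Lett. A} 142 (1989).
\bibitem{Ta} T. Tao, The weak-type $(1,1)$ of Fourier integral operators of order $-(n-1)/2$, \emph{J. Aust. Math. Soc.} 76 (2004).
\bibitem{WaYa} Y. Wang and L. Yan, Sharp $L^p$-estimates for wave equation on $ax+b$ groups, arXiv:2506.17531.
\end{thebibliography}

\end{document}
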